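\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\N}{\mathcal N}
\newcommand{\ls}{\lesssim}

\title[Sharp bilinear spectral cluster estimates]
{Sharp bilinear spectral cluster estimates on manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $M$ be a compact Riemannian manifold of dimension $n$, with smooth metric
and smooth boundary. Give its Laplacian $\Delta$ Dirichlet or Neumann
conditions, and write $\chi_\la$ for the spectral projection of
$\sqrt{-\Delta}$ onto $[\la-1,\la]$. We are interested in the best growth rate
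$\Lambda$ in
\begin{equation}\label{bilin}
\|\chi_\la f\,\chi_\mu g\|_{L^2(M)}\ls\Lambda(\mu)\,
\|f\|_{L^2(M)}\|g\|_{L^2(M)},\qquad\la\ge\mu\ge1 .
\end{equation}

On closed manifolds the answer is known. Extending the linear bounds of Sogge
\cite{So}, Burq, G\'erard and Tzvetkov \cite{BGT1,BGT2} obtained $\mu^{1/4}$
for $n=2$ and $\mu^{(n-2)/2}$ for $n\ge3$, with a logarithmic loss when $n=3$.
That loss was recently removed by Gan, Zhang and Zhu \cite{GZZ}.

A boundary allows stronger concentration, because of whispering gallery modes
\cite{Gr}. The expected linear bounds are
\begin{equation}\label{lin}
\|\chi_\la\|_{L^2\to L^q}\ls
\la^{(\frac23+\frac{n-2}2)(\frac12-\frac1q)}+\la^{n(\frac12-\frac1q)-\frac12}.
\end{equation}
Smith and Sogge \cite{SS} proved them for $n=2$, for $n=3$ and $q\ge5$, and for
$n\ge4$ and $q\ge4$. Blair, Smith and Sogge \cite{BSS} proved \eqref{bilin}
with the sharp rate $\mu^{1/3}$ when $n=2$. For $n=3$ they obtained
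$\mu^{2/3}(\log\mu)^{1/2}$, along with a trilinear estimate with constant
$(\mu\nu)^{5/6}$. We know of no later improvement. Their argument applies to
every Lipschitz metric, and in that class the exponent $\frac23$ cannot be
lowered \cite{SS94}.

Here we determine the sharp rate in all the remaining dimensions. Nothing is
assumed about the curvature of the boundary.

\begin{theorem}\label{main}
For either boundary condition, \eqref{bilin} holds with
\[
\Lambda(\mu)=\begin{cases}\mu^{\frac7{12}}&n=3,\\
\mu^{\frac{n-2}2}&n\ge4.\end{cases}
\]
If $n=3$ and $\la\ge\mu\ge\nu\ge1$, then for every $\eps>0$
\begin{equation}\label{trilin}
\|\chi_\la f\,\chi_\mu g\,\chi_\nu w\|_{L^2}\ls_\eps
\bigl(\mu^{\frac7{12}}\nu^{\frac34+\eps}+\mu^{\frac12+\eps}\nu\bigr)
\|f\|_{L^2}\|g\|_{L^2}\|w\|_{L^2}.
\end{equation}
\end{theorem}

For $n=3$ the bilinear bound is attained on the ball, by taking $f=g$ to be a
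gallery mode concentrated in a $1\times\mu^{-1/2}\times\mu^{-2/3}$
neighborhood of the equator. For $n\ge4$ it is attained by clusters peaking at
a point. So is the trilinear bound $\mu^{(n-2)/2}\nu^{(n-1)/2}$, which follows
from it and from the estimate \cite{Sm}
\begin{equation}\label{sup}
\|\chi_\nu\|_{L^2\to L^\infty}\ls\nu^{\frac{n-1}2}.
\end{equation}

Apart from $\eps$, which we have not removed, both terms in \eqref{trilin} are
needed on the Neumann ball. The second comes from three clusters peaking at one
point. The first dominates when $\nu\le\mu^{1/3}$. In that range let $f=g$ be a
sum of gallery modes of degree $l\approx\mu$ and orders in $[l-\nu,l]$, with
$|f|^2\approx\mu^{2/3}(\mu\nu)^{1/2}$ on a
$\nu^{-1}\times(\mu\nu)^{-1/2}\times\mu^{-2/3}$ box, and let $w$ be a cluster
of size $\nu$ on that box.

Taking $f=g$ when $n=3$ gives $\|\chi_\la\|_{L^2\to L^4}\ls\la^{7/24}$, in
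place of the bound $\la^{1/3}$ of \cite{Sm}. Hence \eqref{lin} holds in three
dimensions for $2\le q\le4$. We do not settle the range $4<q<5$.

We begin, as in \cite{SS}, by doubling $M$ and decomposing according to the
angle with the boundary. Each piece satisfies free estimates on slabs whose
length is the time between reflections. Section \ref{S:slab} is a version of
that result of \cite{SS}, with the size of the boundary curvature as a
parameter. The gain comes from not simply adding over slabs. Waves with
different tangential velocities meet in few slabs, which we show using a
Whitney decomposition as in \cite{TVV} and an interaction functional of the
kind used in \cite{PV}. Nearly parallel waves either leave the boundary, where
it is concave, or disperse tangentially through many reflections, where it is
convex. Tangential dispersion is known in model convex domains from explicit
formulas \cite{Iv,ILP}. We derive what we need from the virial identity for the
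normal motion. It supplies an almost commuting vector field, which we use in
the manner of \cite{Kl}.

\section{Microlocal Reductions}\label{S:red}

Unlabelled norms are $L^2$ norms or $L^2$ operator norms. We use the
semiclassical calculus and Egorov's theorem \cite{Zw}. Functions are said to be
microlocalized in a set if this holds modulo $O(h^\infty)$, and we discard such
errors.

In normal coordinates the double of $M$ has metric
$dy^2+\mathrm g_{ij}(x',|y|)dx^idx^j$, and clusters extend to odd or even
functions of $y$. Let $u$ be a normalized cluster of frequency $1/h$, cut off
to a small chart in which the metric is nearly Euclidean. Then
$\|(h^2\Delta+1)u\|\ls h$. For symbols that are Lipschitz in position and
smooth in frequency, the leading order rules for products and adjoints hold up
to $O(h)$, so this bound survives frequency cutoffs; see \cite[\S2]{BSS} and
\cite[\S2]{KST}. On the part $u_e$ where $hD$ is away from the unit sphere,
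elliptic regularity in $L^2$ and $L^{2n}$ gains a factor $h$. Sobolev embedding
then gives
\begin{equation}\label{ell}
\|u_e\|\ls h,\qquad\|u_e\|_{L^\infty}\ls h^{1-\frac n2}.
\end{equation}
These parts contribute $O(\mu^{(n-2)/2})$ to \eqref{bilin}.

What remains is a finite sum of pieces, each with $hD$ in a small ball about a
unit vector $\vartheta$. If $t$ is a linear coordinate with
$dt(\vartheta)\ne0$, elliptic factorization gives
$(hD_t+\Op(p))u=O_{L^2}(h)$ with $p$ real. In particular $u$ is bounded in
$L^\infty_tL^2$.

Let $f,g$ be such pieces, with parameters $h_1=1/\la$ and $h=1/\mu$ and with
directions $\vartheta,\vartheta'$. Conjugating $f$ if necessary, assume
$\vartheta\cdot\vartheta'\ge0$. Fix a small $\delta$, and take the balls and
charts much smaller. There are three cases.

(i) $|\vartheta-\vartheta'|\ge\delta$. Take $t$ along $\vartheta+\vartheta'$
and $s$ along $\vartheta-\vartheta'$. Lemma \ref{flux}(b) below, whose proof
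only needs a Lipschitz symbol, and Bernstein's inequality give
$\|fg\|^2\ls\mu^{n-2}$.

(ii) $|\vartheta-\vartheta'|<\delta$ and $|dy(\vartheta)|\ge2\delta$. Take
$t=y$. On each side of $t=0$ the symbol is smooth, and the propagator has
kernel $O(h^{1-n}\langle(t-t')/h\rangle^{-(n-1)/2})$. By $TT^*$,
$\|fg\|^2\ls\|g\|_{L^2_tL^\infty}^2\ls\mu^{n-2}$, with an extra $\log\mu$ if
$n=3$. Nearly parallel pieces in an interior chart are treated in the same way.

(iii) Both directions are within $O(\delta)$ of one tangential direction. Let
$t$ be any unit tangential coordinate with $dt(\vartheta)\ge\frac12$. Write the
other variables as $(x,y)\in\R^m\times\R$, where $m=n-2$, and put $z=(x,\xi)$.
The symbol has the form $p(t,z,|y|,\eta)$, where $p$ is smooth, even in $\eta$,
and strictly convex in $(\xi,\eta)$. We make a Galilean change of variables, a
linear change and a parabolic dilation, and modify $p$ away from the
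microsupports. This multiplies $h$ and $h_1$ by a fixed constant, and lets us
assume $t\in[0,1]$ and
\begin{equation}\label{symbol}
p=\tfrac12(|\xi|^2+\eta^2)+r=p_0(t,z)+y\,k(t,z,y)+\eta^2q(t,z,y,\eta).
\end{equation}
Here $r\in C_c^\infty$, and a large fixed number of its derivatives are bounded
by a small constant $c_0$.

Let $H$ be the quantization of $p(t,z,|y|,\eta)$ that is Weyl in $z$ and left
in $(y,\eta)$. Define $H_\pm$ in the same way from the smooth symbols
$p(t,z,\pm y,\eta)$, and $H_0$ from $p_0$. Then
\[
H=1_{y>0}H_++1_{y<0}H_-,\qquad H-H^*=O(h).
\]
We also write $\xi,\eta$ for $hD_x,hD_y$. Set $P=D_t+h^{-1}H$, define $P_\pm$
likewise, and let
\[
\|u\|_{X(I)}=\|u\|_{L^\infty(I;L^2)}+\|Pu\|_{L^1(I;L^2)}.
\]
Any operator applied to $f$ is understood to have the same symbol, quantized
with $h_1$ in place of $h$. The bilinear part of Theorem \ref{main} is now a
consequence of the following.

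\begin{theorem}\label{red}
Let $h_1\le h$. Suppose $f$ and $g$ are microlocalized in a fixed compact set
and have norm at most $1$ in $X([0,1])$. Then for every interval
$I_0\subset[0,1]$ and every $\eps>0$,
\[
\|fg\|_{L^2(I_0\times\R^{m+1})}^2\ls
\begin{cases}h^{-\frac76}|I_0|^{\frac12}+h^{-1-\eps}&m=1,\\
h^{-m}&m\ge2.\end{cases}
\]
\end{theorem}

We may assume that $\eps$ and $h$ are small.

\section{Estimates on Short Slabs}\label{S:slab}

Let $s$ be a linear spatial coordinate with dual variable $\sigma$. Let
$\ell\gtrsim h$ and $\omega=\langle(s-s_0)/\ell\rangle^{-1}$. If
$|\chi^{(j)}(s)|\ls\ell^{-j}\omega^2$ for $j=1,2$, then Taylor's formula,
applied in the kernel of the commutator, gives
\begin{equation}\label{comm}
\tfrac ih[H,\chi]=\chi'\Op(\partial_\sigma p)+h\ell^{-2}\omega\mathcal R\omega,
\qquad\|\mathcal R\|\ls1 .
\end{equation}
We will also use that a microlocal cutoff at frequency scale $\beta$ commutes
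with $\omega$ up to $O(h/\beta\ell)\,\omega$.

\begin{lemma}\label{flux}
{\rm(a)} If $u$ has frequencies in $\theta/4\le\pm\eta\le4\theta$, and
$\ell\theta\gtrsim h$, then
\[
\frac\theta\ell\int_I\|\langle y/\ell\rangle^{-1}u\|^2dt\ls
\|u\|^2_{L^\infty L^2}+\Bigl|\int_I\langle Pu,\arctan(y/C\ell)u\rangle dt\Bigr|
\]
for a large fixed $C$. The same holds with $P$ replaced by $P_+$ or $P_-$.

{\rm(b)} Suppose $f,g$ are microlocalized in boxes of frequency width $\beta$,
on which $\partial_\sigma p$ equals $v(t)+O(\beta)$ and $v'(t)+O(\beta)$
respectively. Suppose $v-v'\ge C\beta$ with $C$ large, and $\ell\beta\gtrsim h$.
Let $\rho_f(t,s)$ be the integral of $|f|^2$ in the remaining variables. Then
\[
\int_I\iint\Bigl\langle\frac{s-s'}\ell\Bigr\rangle^{-2}
\rho_f(t,s)\rho_g(t,s')\,ds\,ds'dt\ls
\frac\ell\beta\,\|f\|_{X(I)}^2\|g\|_{X(I)}^2 .
\]
\end{lemma}

\begin{proof}
For (a), differentiate $\langle\arctan(y/C\ell)u,u\rangle$ in $t$ and use
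\eqref{comm}. Since $\partial_\eta p=(1+O(c_0))\eta$, the main term has a fixed
sign and is comparable to
$(\theta/C\ell)\|\langle y/C\ell\rangle^{-1}u\|^2$. The commutator errors are
smaller by $O(1/C)$.

For (b), differentiate $\iint\arctan((s-s')/\ell)\rho_f\rho_g\,ds\,ds'$. By
\eqref{comm}, the result is $\ell^{-1}(v-v'+O(\beta))$ times the inner double
integral above. The remaining terms come from $Pf$, $Pg$ and $H-H^*$, and their
integrals are $O(\|f\|_X^2\|g\|_X^2)$.
\end{proof}

Let $h^{2/7}\ls\kappa\le1$. We call $u$ \emph{$\kappa$-flat} on $I$ if
$|I|\ls\kappa^{1/2}$ and $u(t)$ is microlocalized in
\begin{equation}\label{box}
|z-z_*(t)|+|y|+\eta^2\ls\kappa ,
\end{equation}
where $z_*$ is a Hamiltonian curve of $p_0$ with $|k(t,z_*(t),0)|\ls\kappa$ on
$I$. On this set $\partial_yp=O(\kappa)$. The flows of $H_\pm$ preserve the
set up to constants, as do all the cutoffs used below. The functions in
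Theorem \ref{red} are $1$-flat.

Fix an even cutoff $\phi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.
Put $\tau_0=(h/\kappa^2)^{1/3}$. For $\tau\ge\tau_0$ let
\[
\theta=\kappa\tau,\qquad d=\kappa\tau^2,\qquad
B_{\le\tau}=\phi(\eta/\theta)\,\phi(y/d),
\]
so that $d\theta=h(\tau/\tau_0)^3$. Let $B_{\tau_0}=B_{\le\tau_0}$, and let
$B_\tau=B_{\le\tau}-B_{\le\tau/2}$ for $\tau=2^j\tau_0\ls1/\kappa$. Then
$u=\sum_\tau B_\tau u$. Each $B_\tau$ is a sum of at most three operators
$B=\psi(\eta/\theta)\chi(y/d)$. Each of these is of one of two types:
\begin{itemize}
\item[(I)] $\tau=\tau_0$, or $\chi$ vanishes near $0$;
\item[(II)] $\psi$ is supported in $\pm[\frac12,2]$, and $\chi$ is constant
near $0$.
\end{itemize}
For $\kappa$-flat $u$, these operators, $B_{\le\tau}$ and $\psi(\eta/\theta)$
all satisfy
\begin{equation}\label{PB}
\|[P,B]u\|\ls\tau^{-1}\|u\| .
\end{equation}
Indeed, $\psi(\eta/\theta)$ is a superposition of translations of size
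$h/\theta$, so its commutator with $H$ is $O(h\kappa/\theta)$ on flat
functions. Also $\psi[H,\chi]=O(h\theta/d)$, by \eqref{comm} and
$\partial_\eta p=O(\eta)$.

Write $E_a(t)=\min(a/h,|ht|^{-1/2})$.

\begin{lemma}\label{slab}
Let $u$ be $\kappa$-flat on an interval $S$ with $|S|\ls\tau$, and let $\Phi$
be a positive measure on $S$. Let $\Psi=\phi(|\xi-\xi(t)|/\alpha)$, where
$h^{1/3}\le\alpha\ls1$. Then
\begin{align}
\int\|\Psi B_\tau u\|_{L^\infty}^2\,d\Phi&\ls
\|(E_\theta E_\alpha^m)*\Phi\|_{L^\infty}\,[u]_S^2,\label{S1}\\
\int\|B_\tau u\|_{L^\infty_yL^2_x}^2\,d\Phi&\ls
\|E_\theta*\Phi\|_{L^\infty}\,[u]_S^2,\label{S2}
\end{align}
where
\[
[u]_S=\inf_S\sum_B\|Bu\|+\tau^{-1}\|u\|_{L^1(S;L^2)}+\|Pu\|_{L^1(S;L^2)}
\ls\|u\|_{X(S)},
\]
the sum being over the terms $B$ of $B_\tau$. With $\|u\|_{X(S)}$ on the right,
$B_\tau$ may be replaced by $\langle y/d\rangle B_\tau$.
\end{lemma}

\begin{proof}
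The operator $(y/d)B$ is a sum of two operators with the same supports as $B$,
so it is enough to treat $v=Bu$. By \eqref{PB}, $\|v\|_{X(S)}\ls[u]_S$. We may
assume that $|S|$ is small and, by approximation, that $\Phi$ has a density.

Let $U_+$ be the propagator of the self-adjoint part of $H_+$. After compact
microlocalization it has a WKB parametrix with phase
$(x-x')\xi+(y-y')\eta-(t-t')(p+O(t-t'))$. Apply stationary phase in
$(\xi,\eta)$, in $\xi$ alone, or in $\eta$ alone. In the variables not
integrated out, what is left is a Fourier integral operator bounded on $L^2$.
This gives the norms
\[
|h(t-t')|^{-\frac{m+1}2},\qquad|h(t-t')|^{-\frac m2},\qquad
|h(t-t')|^{-\frac12}
\]
on $L^1\to L^\infty$, $L^1_xL^2_y\to L^\infty_xL^2_y$ and
$L^1_yL^2_x\to L^\infty_yL^2_x$ respectively.

Let $\|\cdot\|_Y^2$ be the expression on the left of \eqref{S1} or \eqref{S2},
and let $K$ be the corresponding constant. In the second case take $\Psi=1$.
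Put $\mathcal O=\Theta\Psi\tilde\psi(\eta/\theta)$, where $\Theta$ cuts off to
\eqref{box} and $\tilde\psi=1$ near the support of $\psi$. By Bernstein's
inequality and Schur's test, the kernel $\mathcal OU_+(t,t')\mathcal O^*$ maps
$Y'$ to $Y$ with norm $O(K)$, even when truncated to $t<t'$. By $TT^*$ and
Duhamel's formula,
\begin{equation}\label{free}
\|\mathcal Ov'\|_Y\ls K^{1/2}
\bigl(\|v'\|_{L^\infty L^2}+\|P_+v'\|_{L^1L^2}\bigr).
\end{equation}

Let $d_0=\kappa\tau_0^2$ and $\omega=\langle y/d_0\rangle^{-1}$. Split
$1=\phi_++\phi_-$ at scale $d_0$, with $\phi_\pm$ supported in
$\pm y\ge-d_0$. By symmetry we only consider $\phi_+v$. We have
\[
P_+\phi_+v=\phi_+Pv+F,\qquad
hF=[H_+,\phi_+]v+\phi_+1_{y<0}(H_+-H_-)v .
\]
Here $H_+-H_-=y\Op(b)$, with $b$ smooth and $O(\kappa)$ on \eqref{box}. Since
$\kappa d_0/h\le\theta/d_0$, \eqref{comm} gives
\begin{equation}\label{Fbound}
\|\omega^{-1}F\|\ls(\theta/d_0)\|\omega v\| .
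\end{equation}
For type (I), $\|\omega v\|\ls(d_0/d)\|u\|$. Thus $\|F\|\ls\tau^{-1}\|u\|$,
and \eqref{free} finishes the proof.

For type (II), we first note that $\|(1-\tilde\psi)F\|\ls\tau^{-1}\|v\|$. In
the first term of $F$, two integrations by parts give the factor
$(\theta/d_0)(h/d_0\theta)^2=1/\tau$. In the second, commuting $\tilde\psi$
with the Lipschitz function $y\phi_+1_{y<0}$ gives $\kappa/\theta=1/\tau$. So
this part is covered by \eqref{free}.

We treat $\tilde\psi F$ by duality. Given $F_0$ of norm $1$ in $Y'$, put
\[
w(t)=\int_{t'>t}U_+(t,t')\mathcal O^*F_0(t')\,d\Phi(t').
\]
This function is $\kappa$-flat, with $\|w\|^2_{L^\infty L^2}\ls K$ and
$\|\Psi\tilde\psi w\|_Y\ls K$. Apply Lemma \ref{flux}(a) to $\tilde\psi w$.
The commutator $[P_+,\tilde\psi]$ contributes $O(K)$, as in \eqref{PB}. So does
the source, since $\Theta$, $\tilde\psi$ and multiplication by the arctangent
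are bounded on $Y$. Hence
$(\theta/d_0)\|\omega\tilde\psi w\|_{L^2L^2}^2\ls K$. By \eqref{Fbound}, and
Lemma \ref{flux}(a) applied to $v$,
\[
\Bigl|\int\langle\tilde\psi F,w\rangle dt\Bigr|\ls
\frac\theta{d_0}\|\omega v\|_{L^2L^2}\|\omega\tilde\psi w\|_{L^2L^2}
\ls K^{1/2}[u]_S.\qedhere
\]
\end{proof}

When $\kappa=1$, the proof applies to any $p$ that is bounded in $C^\infty$
near the microsupport, is even in $\eta$, and has Hessian in $(\xi,\eta)$ close
to the identity. Taking $\Phi$ to be Lebesgue measure and $\alpha\approx1$, we
obtain
\begin{equation}\label{S0}
\|B_\tau u\|^2_{L^2(S;L^\infty)}\ls[u]_S^2\cdot
\begin{cases}h^{-1}\log(2\tau/\tau_0)&m=1,\\
h^{-m}\tau\log(C/\tau)&m\ge2,\ \kappa=1.\end{cases}
\end{equation}

\section{Reduction to Tangential Tubes}

Fix an interval of length $L\le1$, and a number $T$, such that
\[
L\ge h^{-\eps}\tau_0,\qquad(L\tau_0)^{1/2}\le T\le L.
\]
Set $\alpha=\kappa T^2/L\ge\kappa\tau_0$. Take a partition of unity in $z$
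subordinate to boxes $\gamma$ of side $L\alpha$ in $x$ and $\alpha$ in $\xi$.
Quantize it, and conjugate by the unitary flow of $H_0$, to obtain operators
$Q_\gamma(t)$ with sum $1$. Since $L\alpha^2\ge h^{1-\eps}$, Egorov's theorem
shows that $Q_\gamma$ is a microlocal cutoff to a tube about a Hamiltonian
curve $z_\gamma(t)$ of $p_0$. The $Q_\gamma$ commute with $B_\tau$ and with
$hD_t+H_0$. By \eqref{symbol}, for any choice of signs,
\begin{equation}\label{PQ}
\Bigl\|\Bigl[P,\sum\pm Q_\gamma\Bigr]u\Bigr\|\ls
(L\alpha)^{-1}\bigl(\|yu\|+\|\eta^2u\|\bigr).
\end{equation}
For $\kappa$-flat $u$ put $u_\gamma=Q_\gamma B_{\le4T}u$. Averaging over signs
and using \eqref{PB}, we get
\begin{equation}\label{l2}
\sum_\gamma\|u_\gamma\|^2_{X(I')}\ls\|u\|_{X(I')}^2,\qquad|I'|\ls T .
\end{equation}
The same holds for the sums $u_\Gamma=\sum_{\gamma\subset\Gamma}u_\gamma$ over
disjoint families $\Gamma$.

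Below, $\gamma\approx\gamma'$ denotes a fixed relation that holds only for
boxes a bounded number of steps apart.

\begin{lemma}\label{sep}
Let $f,g$ be $\kappa$-flat on a subinterval $I$, and let $\tau\le T$. Then
\[
\Bigl\|fB_\tau g-\sum_{\gamma\approx\gamma'}f_\gamma B_\tau g_{\gamma'}
\Bigr\|_{L^2(I)}^2\ls K_\tau
\Bigl(\frac{|I|}T+\log^2\frac2{\kappa T}\Bigr)\|f\|^2_{X(I)}\|g\|^2_{X(I)} .
\]
Here $K_\tau=h^{-1}\log^3(2\tau/\tau_0)$ if $m=1$, and
$K_\tau=h^{-m}\tau\log^3(2/\tau)$ if $m\ge2$ and $\kappa=L=1$. The terms of the
sum are almost orthogonal at each time, and remain so with $B_{\le T}$ in place
of $B_\tau$.
\end{lemma}

\begin{proof}
Normalize $f$ and $g$. We first remove $(1-B_{\le4T})f$. Its part with
$|\eta|\ls\kappa T$ lies in $|y|\ge8\kappa T^2$, where $B_\tau g$ is
negligible. The rest is a sum of dyadic pieces $f'$ with
$\pm\eta\approx\theta'\gtrsim\kappa T$. By \eqref{PB}, $\|f'\|_{X(I')}\ls1$ on
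intervals $I'$ of length at most $\theta'/\kappa$. Cut $I'$ into slabs $S$ of
length about $\tau$, and put $\omega=\langle y/d\rangle^{-1}$. Since
$1/\tau\ls\theta'/d$, \eqref{comm} and Lemma \ref{flux}(a) give
\[
\sum_S\sup_S\|\omega f'\|^2\ls1+\frac{\theta'}d\int_{I'}\|\omega f'\|^2dt\ls1.
\]
Combining this with \eqref{S0} for $\omega^{-1}B_\tau g$, we find
$\|f'B_\tau g\|^2_{L^2(I)}\ls K_\tau(1+\kappa|I|/\theta')$. The square roots
sum over $\theta'$ to an acceptable bound.

We are left with $\sum_{\gamma,\gamma'}f_\gamma B_\tau g_{\gamma'}$, and may
assume $|I|\le T$. Make a Whitney decomposition in the variables $(x/L,\xi)$.
It groups the pairs into products $\Gamma\times\Gamma'$ of dyadic cubes of side
$\beta\ge\alpha$ at distance about $C\beta$, with $C$ large. The pairs left
over define the relation $\gamma\approx\gamma'$.

At time $t$, the product $f_\Gamma B_\tau g_{\Gamma'}$ is localized within
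$O(L\beta)$ of $x_\Gamma(t)$. Its Fourier transform in $x$ is localized within
$O(\beta/h_1)$ of $(h^{-1}+h_1^{-1})\xi_\Gamma(t)$. For fixed $\beta$ these
products are therefore almost orthogonal. The same reasoning proves the last
assertion of the lemma.

Fix a pair $\Gamma,\Gamma'$. The product is negligible unless the two tubes
meet in $x$ at some time. In that case
$|\xi_\Gamma-\xi_{\Gamma'}|\approx C\beta$ at that time, and this vector
changes by only $O(c_0C\beta)$. On the microsupports we have
$|y|+\eta^2\ls\alpha$. So Lemma \ref{flux}(b) applies, with $s$ the component
of $x$ along $\xi_\Gamma-\xi_{\Gamma'}$.

Take $\ell=\beta\tau$, so that $\ell\beta\ge h$. For $a\in\mathbb Z$ let
$\omega_a=\langle(s-s_\Gamma(t))/\ell-a\rangle^{-1}$. By \eqref{comm},
$\|[P,\omega_a]u\|\ls\tau^{-1}\|\omega_au\|$ for $u=f_\Gamma$ and
$u=g_{\Gamma'}$. On a slab $S$ of length about $\tau$, Gronwall's inequality
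gives
\begin{equation}\label{cell}
\|\omega_au\|_{X(S)}\ls\inf_S\|\omega_au\|+\|\omega_aPu\|_{L^1(S;L^2)}.
\end{equation}
The last terms are square summable over $a$ and $S$. For the first terms, Lemma
\ref{flux}(b) gives
\[
\sum_{S,a}\inf_S\|\omega_af_\Gamma\|^2\inf_S\|\omega_ag_{\Gamma'}\|^2
\ls\Bigl(1+\frac\ell{\tau\beta}\Bigr)\|f_\Gamma\|_X^2\|g_{\Gamma'}\|_X^2 .
\]
Now use $\sum_a\omega_a^4\approx1$, and apply \eqref{S0} to
$\omega_ag_{\Gamma'}$. This bounds $\|f_\Gamma B_\tau g_{\Gamma'}\|^2_{L^2(I)}$
by the constant in \eqref{S0} times $\|f_\Gamma\|_X^2\|g_{\Gamma'}\|_X^2$, and
\eqref{l2} sums the pairs at scale $\beta$.

If $m\ge2$ there are $O(\log(2/\tau))$ scales, and we are done. If $m=1$ we use
this bound for the $O(\log(2\tau/\tau_0))$ scales $\beta\le\theta$. For
$\beta>\theta$, Bernstein's inequality and Lemma \ref{flux}(b) with
$\ell=h/\beta$ give the constant $\theta/h\beta$ instead. Its square roots sum
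geometrically.
\end{proof}

\begin{proof}[Proof of Theorem \ref{red} for $m\ge2$]
Take $\kappa=L=1$. The levels $\tau\approx1$ are covered by \eqref{S0}. For the
others, apply Lemma \ref{sep} with $T=\max(\tau^{2/3},h^{1/6})$. The error is
$O(h^{-m}\tau^{1/4})$. By \eqref{S1} and \eqref{l2}, on each of the $1/\tau$
slabs the terms $\gamma\approx\gamma'$ contribute at most
\[
\int|ht|^{-1/2}E_\alpha^m\,dt\ls h^{-m}\alpha^{m-1}\le h^{-m}T^2.
\]
Thus $\|fB_\tau g\|^2\ls h^{-m}(\tau^{1/4}+h^{1/3}/\tau)$. The square roots are
summable over dyadic $\tau\in[h^{1/3},1]$.
\end{proof}

\section{The Three Dimensional Estimate}

Now let $m=1$. We first take $\kappa=L=1$ and $T=T_1\approx h^{1/7}$, and mark
the resulting operators with a superscript $1$. Put
\[
f^\gamma=Q^1_\gamma B^1_{\le4T_1}f,\qquad g^\gamma=Q^1_\gamma B^1_{\le T_1}g.
\]
Using \eqref{S0} for $\tau>T_1$ and Lemma \ref{sep} for $\tau\le T_1$, we obtain
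\begin{equation}\label{pass1}
\|fg\|^2_{L^2(I_0)}\ls h^{-1-\eps}\Bigl(1+\frac{|I_0|}{T_1}\Bigr)
+\sum_{\gamma\approx\gamma'}\|f^\gamma g^{\gamma'}\|_{L^2(I_0)}^2 .
\end{equation}

We sort the last sum by the size of $k$, which measures the curvature of the
boundary along the tube. For dyadic $\kappa\in[T_1^2,1]$, group the boxes into
squares $\Omega$ of side $\kappa$. Let $z_\Omega(t)$ be the Hamiltonian curve
from the center of $\Omega$, and let $k_\Omega(t)=k(t,z_\Omega(t),0)$. Along
the tubes in $\Omega$ we have $k=k_\Omega+O(c_0\kappa)$. So for each $\gamma'$
and $t$ there is a $\kappa$ such that the square containing $\gamma'$ satisfies
\begin{equation}\label{size}
\kappa/2\le|k_\Omega(t)|\le3\kappa.
\end{equation}
Here, and in \eqref{J}, the lower bound is dropped when $\kappa=T_1^2$.

Cut $I_0$ into intervals $I$ of length about $\min(|I_0|,\kappa^{1/2})$. On
$I$, the derivative $k_\Omega'$ is constant up to $O(\kappa^{1/2})$. Hence the
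part of $I$ where \eqref{size} holds is covered by $O(1)$ intervals
$J\subset I$ on which
\begin{equation}\label{J}
\kappa/4\le|k_\Omega|\le4\kappa,\qquad|k'_\Omega|\le\kappa/L,\qquad L=|J|.
\end{equation}
Let $G_\Omega=\tilde Q_\Omega B^1_{\le4\sqrt\kappa}\,g$, where
$\tilde Q_\Omega$ is a tube cutoff at scale $\kappa$ that equals $1$ near all
the tubes in $\Omega$. Then
$g^{\gamma'}=Q^1_{\gamma'}B^1_{\le T_1}G_\Omega$ for $\gamma'\subset\Omega$. As
in \eqref{l2}, $\sum_\Omega\|G_\Omega\|^2_{X(I)}\ls1$.

\begin{proposition}\label{tube}
For each such $J$, with $\tau_0=(h/\kappa^2)^{1/3}$,
\[
h\sum_{\gamma\approx\gamma'\subset\Omega}\|f^\gamma g^{\gamma'}\|^2_{L^2(J)}
\ls\Bigl((L/\tau_0)^{1/2}+h^{-2\eps}(1+L/T_1)\Bigr)\|G_\Omega\|^2_{X(J)}.
\]
\end{proposition}

This implies Theorem \ref{red}. The first term, summed over $\Omega$, $J$ and
$I$, is at most
\[
h^{-1/6}\kappa^{1/3}\bigl(|I_0|^{1/2}+\kappa^{-1/4}|I_0|\bigr)
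\ls h^{-1/6}\kappa^{1/12}|I_0|^{1/2},
\]
which is summable in $\kappa$. The other terms contribute
$O(h^{-1-3\eps}(1+h^{-1/7}|I_0|))$ to \eqref{pass1}. This is acceptable after
renaming $\eps$.

We turn to the proof of the proposition. Write $G=G_\Omega$, and normalize
$\|G\|_{X(J)}=1$. The functions $f^\gamma$, $g^{\gamma'}$ and $G$ are
$\kappa$-flat on $J$. On subintervals of length at most $T_1$ we have
$\|f^\gamma\|_X\ls1$ and $\sum\|g^{\gamma'}\|_X^2\ls1$. From now on $B_\tau$
is defined using this value of $\kappa$. Set
\[
R=\tau/\tau_0,\qquad T=(L\tau_0)^{1/2}R^{1/16},\qquad
M_\tau=h\sum\|f^\gamma B_\tau g^{\gamma'}\|^2_{L^2(J)} .
\]
It suffices to show that
\begin{equation}\label{goal}
M_\tau\ls(L/\tau_0)^{1/2}R^{-1/20}+h^{-\eps}(1+L/T_1).
\end{equation}
By \eqref{S0}, $M_\tau\ls\log(2R)(1+L/\tau+L/T_1)$. This proves \eqref{goal}
if $L\le h^{-\eps}\tau_0$, which includes the case $\kappa=T_1^2$. It also
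proves it if $\tau\ge\min(T,T_1)$.

In the remaining case $T\le L(\tau_0/L)^{7/15}$. It follows that
$\kappa T\le h^{7/45}\ll T_1$ and $\kappa T^2\le h^{14/45}\ll T_1^2$.
Therefore
\begin{equation}\label{same}
B_\tau g^{\gamma'}=Q^1_{\gamma'}B_\tau G ,
\end{equation}
and the same holds for each term $B$ of $B_\tau$.

Conjugate by a phase space translation and a phase factor, so that $z_\Omega$
becomes $0$ and $p_0=O(|z|^2)$. Then measure $t$ in units of $L$, $(x,y)$ in
units of $\kappa L^2$, and $(\xi,\eta)$ in units of $\kappa L$, by a unitary
dilation. The semiclassical parameter becomes $(\tau_0/L)^3\le h^{3\eps}$. Both
$\|u\|_X$ and $h\|u\|^2_{L^2L^\infty}$ are invariant. \emph{For the rest of
this section, $h,\tau,T,\alpha$ denote the rescaled quantities.} Thus
$J=[0,1]$ and
\begin{equation}\label{par}
\tau=h^{1/3}R,\qquad h^{1/3}\le\alpha=T^2=h^{1/3}R^{1/8}\le\tau\le T\le h^{7/45},
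\end{equation}
and $(L/\tau_0)^{1/2}$ has become $h^{-1/6}$.

Cut $k$ off to $k_\Omega(t)$ outside a set $|z-z_\Omega|+|y|\ls\kappa$ of the
original variables, and symmetrize the term containing $q$. This changes $PG$
by $O(\|G\|)$, and replaces $H$ by the self-adjoint operator
\[
H=H_0+N,\qquad N=\eta\,\mathsf q\,\eta+|y|\,\mathsf k .
\]
By \eqref{J} and $L^2\ls\kappa$, the symbols of $\mathsf q$ and $\mathsf k$ are
bounded in $C^\infty$ as functions of $(t,z,|y|,\eta)$. That of $\mathsf k$
does not depend on $\eta$. The differences $\mathsf q-\frac12$ and
$\mathsf k-k_\Omega/\kappa$ are $O(c_0)$. So are their gradients in $z$, and
their images under $(y\partial_y-\eta\partial_\eta)^j$ for $j\le6$. The
operator $H_0$ differs from $\frac12\xi^2$ by a symbol whose Hessian is
$O(c_0)$ and whose higher derivatives are bounded.

\subsection*{The concave case}
Suppose $k_\Omega<0$. We claim that each term $B$ of $B_\tau$ satisfies
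\begin{equation}\label{smooth}
\int_0^1\|BG\|^2dt\ls\tau .
\end{equation}
Granting this, apply \eqref{S0} on slabs of length $\tau^{3/2}$. By
\eqref{same}, and since the rescaled $T_1$ exceeds $\tau$,
\[
\sum_{\gamma',S}[g^{\gamma'}]_S^2\ls
\tau^{-3/2}\sum_B\int_0^1\|BG\|^2dt+\tau^{-3/2}(\tau^{1/2})^2+1\ls\tau^{-1/2}.
\]
Thus $M_\tau\ls h^{-1/6}R^{-1/2}\log(2R)$, which gives \eqref{goal}.

To prove \eqref{smooth} we commute with a function of the dilation generator
$A=\frac12(yD_y+D_yy)$, a device used in \cite{Sof}. Let
$F(\cdot)=\arctan(\cdot/\varrho)$, where $\varrho=C\tau^3/h$ and $C$ is large.
By homogeneity,
\[
\eta F(A)=F(A-i)\eta,\qquad|y|^{1/2}F(A)=F(A+\tfrac i2)|y|^{1/2}.
\]
Hence
\begin{multline*}
i[H,F(A)]=i\eta\bigl(\mathsf qF(A-i)-F(A+i)\mathsf q\bigr)\eta\\
+i|y|^{1/2}\bigl(\mathsf kF(A+\tfrac i2)-F(A-\tfrac i2)\mathsf k\bigr)|y|^{1/2}.
\end{multline*}
If $\mathsf q$ and $\mathsf k$ are replaced by $\frac12$ and $k_\Omega/\kappa$,
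then $i$ times each bracket is positive and comparable to $F'(A)$.

The errors made in this replacement are $O(c_0)F'(A)$ as quadratic forms. To
see this, use the spectral projections of $A$ onto the intervals $[j,j+1)$. Six
commutations with $A$ show that the $(j,l)$ blocks of $\mathsf q-\frac12$ and
$\mathsf k-k_\Omega/\kappa$ are $O(c_0\langle j-l\rangle^{-6})$. In that block
we may subtract the constant $F(j)$ from $F$, which leaves a factor
$O(\langle j-l\rangle^3F'(j)^{1/2}F'(l)^{1/2})$. Schur's test now applies.

Integrating $\frac d{dt}\langle F(A)G,G\rangle$ therefore gives
\begin{equation}\label{mourre}
\int_0^1\|\langle A/\varrho\rangle^{-1}\eta G\|^2
+\|\langle A/\varrho\rangle^{-1}|y|^{1/2}G\|^2\,dt\ls h\varrho\approx\tau^3.
\end{equation}
Finally, for $B=\psi\chi$ and any $v$ we can write
\[
B^*v=\eta v_1+|y|^{1/2}v_2,\qquad
\|\langle A/\varrho\rangle v_j\|\ls\tau^{-1}\|v\|.
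\]
If $\chi$ vanishes near $0$, take $v_1=0$. For type (II), take
$v_1=\chi\eta^{-1}\psi v$; the commutator term is supported where
$|y|\approx\tau^2$. At the lowest level, subtract from $B^*v$ a bump supported
where $y\approx\tau^2$ with the same integral in $y$, and integrate the
difference. By duality, \eqref{mourre} implies \eqref{smooth}.

\subsection*{The convex case}
Suppose $k_\Omega>0$. In $N$ we replace $|y|$ by $\hat y=(y^2+h^2)^{1/2}$.
This changes $P$ by $O(1)$ on functions microlocalized where $\partial_yp$ is
bounded, and in particular on $G$. Let $U$ be the unitary propagator. For an
operator $\mathcal O$ write $\dot{\mathcal O}=i[P,\mathcal O]$. Then $\dot N$
has the same form as $N$, with bounded coefficients. With $C$ large, set
\[
e=C\max(\tau^2,h^{4/9}),\qquad\N=\eta^2+\hat y+e,\qquad\Pi=\phi(N/e),\qquad
W=\alpha\tau .
\]
By \eqref{par},
\begin{equation}\label{W}
e\ls\alpha,\qquad\alpha^2+e^{3/2}+h/\alpha\ls W\le(h/\tau)^{1/2}.
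\end{equation}

All iterated commutators of $y$ and $\eta$ with $\hat y$, $\mathsf q$ and
$\mathsf k$ are $O(h)$, and $h\ll e^2$. Moreover $N$ is a small relative
perturbation of $\frac12\eta^2+(k_\Omega/\kappa)\hat y$. Expanding the squares
therefore gives, for $j=1,2$,
\begin{equation}\label{equiv}
\begin{gathered}
\|(N+e)^ju\|\approx\|\N^ju\|\approx\|\eta^{2j}u\|+\|y^ju\|+e^j\|u\|,\\
\|\N^{j-1}\dot Nu\|\ls\|\N^ju\|.
\end{gathered}
\end{equation}
We record three consequences. First,
\begin{equation}\label{star}
\|U(t,s)u\|_*\ls\|u\|_*,\qquad\text{where}\quad
\|u\|_*=\alpha^{-2}\|z^2u\|+e^{-2}\|\N^2u\|
\end{equation}
and $z^2=x^2+\xi^2$. For the second term, apply Gronwall's inequality to
$(N+e)^2u$. For the first, apply it using
$\|(z^2)\dot{}\,u\|\ls\|z^2u\|+\|z\N u\|+\|\N^2u\|$ and
$\|z\N u\|^2\le\|z^2u\|\,\|\N^2u\|$.

Second,
\begin{equation}\label{Pi}
\|\N^2\Pi\|+\|\N^2\dot\Pi\|\ls e^2.
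\end{equation}
Indeed, write $\Pi=(1+N/e)^{-2}\phi_1(N/e)$. Differentiate the first factor
using \eqref{equiv}, and the second using the Helffer--Sj\"ostrand formula. The
same argument shows that each commutation of $\Pi$ or $\dot\Pi$ with $x$ or
$\xi$ gains a factor $h$.

Third,
\begin{equation}\label{tail}
\|B_\tau(1-\Pi)\|\ls h/\tau e .
\end{equation}
For this, note that $[N,B_\tau]=O(h/\tau)$ and
$\|NB_\tau u\|\ls\tau^2\|B_\tau u\|+(h/\tau)\|u\|$. Let
$\Pi'=1_{[e,\infty)}(N)$, and write $B_\tau\Pi'=B_\tau N\,\Pi'N^{-1}$. Then
$\|B_\tau\Pi'\|\le\frac12\|B_\tau\Pi'\|+O(h/\tau e)$, which gives
\eqref{tail}.

By \eqref{tail} and Bernstein's inequality, if $Q$ is a tangential cutoff of
frequency width $\alpha$, then
\begin{equation}\label{tail2}
\|QB_\tau(1-\Pi)\|^2_{L^2\to L^\infty}\ls
\frac{\alpha\tau}{h^2}\Bigl(\frac h{\tau e}\Bigr)^2\le h^{-8/9}.
\end{equation}

Cut $[0,1]$ into slabs $S_j$ of length about $\tau$. The next lemma expresses
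tangential dispersion from one slab to another.

\begin{lemma}\label{disp}
Let $\Xi_j=\phi((x-a_j)/CW)\,\phi(\xi/C\alpha)$, where $|a_j|\ls\alpha$. Then
\[
h\sum_j\|B_\tau\Xi_ju\|^2_{L^2(S_j;L^\infty)}\ls
h^{-1/6}R^{-3/16}\log(2R)\,\|u\|_{X([0,1])}^2 .
\]
The same holds with the origin moved to any Hamiltonian curve that, in the
original variables, is within $O(\kappa)$ of $z_\Omega$.
\end{lemma}

Let us first deduce \eqref{goal}. Apply Lemma \ref{sep} to $f^\gamma$ and
$g^{\gamma'}$, in the original variables, with the present $\kappa,L,T$ and on
subintervals of $J$ of length at most $T_1$. Since
$L/T=(L/\tau_0)^{1/2}R^{-1/16}$ in those variables, the error is acceptable.

Call the new tube operators $Q_\zeta$. After rescaling, their boxes have size
$\alpha\times\alpha$. On each $S_j$, divide a tube into cells of width $W$ that
move with it. By \eqref{cell}, the $L^\infty L^2$ norms of the first factor
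over these cells are square summable, with sum $O(1)$. So we need only estimate
the second factor in $L^2L^\infty$, on the worst cell of each slab. By
\eqref{same} that factor is $B_\tau Q_\zeta Q^1_{\gamma'}G$.

Replacing $G$ by $\Pi G$ costs $O(h^{1/9})$ in $M_\tau$, by the proof of
\eqref{tail2} and the almost orthogonality of the tube operators. As in
\eqref{PQ}, the commutator of $P$ with a signed sum of tube operators is
bounded by $\alpha^{-1}\|\N\,\cdot\|$. Since $e\ls\alpha$, \eqref{Pi} gives
\[
\sum_{\zeta,\gamma'}\|Q_\zeta Q^1_{\gamma'}\Pi G\|^2_{X([0,1])}\ls1 .
\]
Applying Lemma \ref{disp} about the center of each tube now yields
\eqref{goal}.

\begin{proof}[Proof of Lemma \ref{disp}]
Moving the origin preserves the stated properties of $H$. By \eqref{tail2} and
Duhamel's formula, it suffices to consider the operators
\[
\mathcal A_j=B_\tau\Xi_j\Pi U(t,0):L^2\to L^2(S_j;L^\infty).
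\]
Let $K=h^{-1}\log(2R)$. Let $\Theta$ be a microlocal cutoff at unit scale,
equal to $1$ near the origin. By \eqref{S0} with $\kappa=1$, the operators
$B_\tau\Theta U(t,s)$ map $L^2$ to $L^2(S_j;L^\infty)$ with norm $O(K^{1/2})$.
We will prove that $\|\mathcal A_j\|^2\ls K$ and that
\begin{equation}\label{offdiag}
\|\mathcal A_j\mathcal A_i^*\|^2\ls
K\Bigl(\frac\tau h\Bigr)^{1/2}\frac{\alpha}{h|j-i|},\qquad|j-i|\ge3 .
\end{equation}
Summing over $i$ then gives
$\sum_i\|\mathcal A_j\mathcal A_i^*\|\ls K\alpha^{1/2}(h\tau)^{-1/4}
=Kh^{-1/6}R^{-3/16}$, and Schur's test finishes the proof.

\smallskip\noindent\emph{Step 1: the range of $\mathcal A_i^*$.}
If $s_0$ is the left endpoint of $S_i$, then
\[
\Xi_i\Pi U(t,s_0)=U(t,s_0)\Xi_i\Pi
+\int_{s_0}^tU(t,s)(\dot\Xi_i\Pi+\Xi_i\dot\Pi)U(s,s_0)\,ds .
\]
Since $W\alpha\ge h$, the tangential calculus gives
$W\dot\Xi_i=\alpha\mathcal R_0+\eta\mathcal R_1\eta+\hat y\mathcal R_2$. The
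$\mathcal R_l$ have bounded symbols that decay rapidly in
$((x-a_i)/W,\xi/\alpha)$. By \eqref{Pi} and $e\ls\alpha$, the adjoints of
$\Xi_i\Pi$, $\tau\dot\Xi_i\Pi$ and $\Xi_i\dot\Pi$ therefore map unit vectors to
vectors $\psi$ with
\begin{equation}\label{data}
\|\psi\|_*\ls1,\qquad\|(x-a_i)\psi\|\ls W .
\end{equation}
It follows that $\|\mathcal A_i\|^2\ls K$. It also follows that the image of a
unit vector under $\mathcal A_i^*$ is a superposition, of total weight
$O(K^{1/2})$, of vectors $U(0,s)\psi$ with $s\in S_i$ and $\psi$ as in
\eqref{data}.

Put $u=U(t,s)\psi$ and $b_0=|j-i|\tau$. To prove \eqref{offdiag} it is enough
to show that, for every $a\in\R$,
\begin{equation}\label{claim}
\int_{S_j}\sup_{|x-a|\le W,\;y}|B_\tau\Theta u|^2\,dt\ls
\Bigl(\frac\tau h\Bigr)^{1/2}\frac W{hb_0}.
\end{equation}
Indeed, by \eqref{tail2}, removing $\Pi$ costs $\tau h^{-8/9}$, while the right
side is at least $\tau/h$. Also $\phi(\xi/C\alpha)$ is an average of
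translations in $x$.

\smallskip\noindent\emph{Step 2: an almost commuting vector field.}
Write $\equiv$ for equality modulo operators $\mathcal E$ that satisfy
$\|\mathcal Eu\|\ls W\|u\|_*$. By \eqref{W} and \eqref{equiv}, these include
terms of the form $O(|z|^2)$, $O(|z|\N)$ and $O(\N^{3/2})$, and in particular
$y\eta$. Let $q_0(t)$ and $k_0(t)$ be the values of the symbols of $\mathsf q$
and $\mathsf k$ at the origin. Both are comparable to $1$. Taylor expansion at
the origin gives
\begin{gather*}
N\equiv q_0\eta^2+k_0\hat y,\qquad
(y\eta)\dot{}\equiv2q_0\eta^2-k_0\hat y,\\
\dot z\equiv\mathcal M(t)z+b_1(t)\eta^2+b_2(t)\hat y,\qquad
\dot N\equiv b_3(t)\eta^2+b_4(t)\hat y .
\end{gather*}
Here $\mathcal Mz=(\xi,0)+O(c_0)z$, the coefficients $b_1,b_2$ are $O(c_0)$,
and all coefficients are bounded in $C^1$.

The first line expresses $\eta^2$ and $\hat y$ in terms of $N$ and
$(y\eta)\dot{}$. Substitute this into the second line. Since $y\eta\equiv0$,
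the terms containing $(y\eta)\dot{}$ can be integrated by parts in $t$. By
\eqref{star}, the vector $(x,\xi,N)$ therefore evolves by a linear system with
scalar coefficients, modulo $\equiv$. Solving it, we find for $t_j\in S_j$ that
\[
U(t_j,s)\,x\,U(s,t_j)\equiv a'x+b\xi+cN,\qquad
|a'|\ls1,\quad|b|\approx b_0,\quad|c|\ls c_0b_0 .
\]
We have $hD_tu=-(N+H_0)u$ and $H_0\equiv0$. By \eqref{data}, the operator
\[
Z=a'x+b\,hD_x-c\,hD_t-a_i
\]
thus satisfies $\|Zu(t_j)\|\ls W$. Moreover $PZu=[P,Z]u$ has norm
$O(\alpha)=O(W/\tau)$, by \eqref{star}.

Let $v$ be $\Theta u$ multiplied by a time cutoff adapted to $S_j$. Commuting
$Z$ with these cutoffs costs a factor $h/\tau\ls W$. So both $v$ and
$v'=W^{-1}Zv$ satisfy
\begin{equation}\label{vv}
\|v\|_{L^2(\R^3)}+\tau\|Pv\|_{L^2(\R^3)}\ls\tau^{1/2}.
\end{equation}

\smallskip\noindent\emph{Step 3: Sobolev's inequality along $Z$.}
Put $c'=c/b=O(c_0)$, and let $\tilde v(t,x,y)=v(t-c'(x-a),x,y)$. In these
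coordinates $Z$ is $b\,hD_x$ plus a real function of $x$, and it commutes with
$B_\tau$. Hence at each time
\begin{equation}\label{GN}
\|B_\tau\tilde v\|^2_{L^\infty}\ls\frac W{hb_0}\,
\|B_\tau\tilde v\|_{L^\infty_yL^2_x}\|B_\tau\tilde v'\|_{L^\infty_yL^2_x}.
\end{equation}
Choose $x(t)$ measurably so as to nearly attain the supremum in \eqref{claim}.
Let $\Phi$ be the image of Lebesgue measure on $S_j$ under
$t\mapsto t+c'(x(t)-a)$. Then $\Phi(I)\le|I|+2W$ for all intervals $I$. By
\eqref{W},
\[
\|E_\tau*\Phi\|_{L^\infty}\ls(\tau/h)^{1/2}+W\tau/h\ls(\tau/h)^{1/2}.
\]
In view of \eqref{GN}, the estimate \eqref{claim} follows once we know that
\begin{equation}\label{last}
\int\|B_\tau\tilde v\|^2_{L^\infty_yL^2_x}\,d\Phi\ls(\tau/h)^{1/2},
\end{equation}
together with the same bound for $\tilde v'$.

Split $v$ smoothly according to whether $|hD_t|$ exceeds a large constant.
Where it does, $P$ is elliptic. By \eqref{vv}, that part and its image under
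$hD_t$ are $O(h\tau^{-1/2})$ in $L^2(\R^3)$. In the new coordinates it is then
$O((h/\tau)^{1/2})$ in $L^\infty_tL^2$. By Bernstein's inequality it
contributes $O(\tau)$ to \eqref{last}.

The other part is compactly microlocalized. Since $c'$ is small, the equation
\[
\sigma+p\bigl(t-c'(x-a),x,\xi+c'\sigma,|y|,\eta\bigr)=0
\]
can be solved there as $\sigma=-\tilde p(t,z,|y|,\eta)$. The symbol $\tilde p$
is smooth, is even in $\eta$, and has Hessian in $(\xi,\eta)$ close to the
identity. Factor as in Section \ref{S:red}. By \eqref{vv}, this part has
bounded $X$ norm, relative to $\tilde p$, on intervals of length about $\tau$.
So \eqref{S2} gives \eqref{last}. The same argument applies to $v'$.
\end{proof}

This completes the proofs of Proposition \ref{tube} and Theorem \ref{red}.

\section{The Trilinear Estimate}

Let $n=3$, and decompose the first two factors as in Section \ref{S:red}.
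Outside case (iii) we have $\|fg\|^2\ls\mu\log(2\mu)$, and \eqref{trilin}
follows from \eqref{sup}.

In case (iii), let $t$ be any admissible tangential coordinate, and put
$d\Phi=\|f(t)g(t)\|^2dt$. Theorem \ref{red} gives
$\Phi(I)\ls\mu^{7/6}|I|^{1/2}+\mu^{1+\eps}$. Summing over dyadic distances,
\begin{equation}\label{pot}
\sup_t\int\nu^2\langle\nu(t-s)\rangle^{-1/2}d\Phi(s)\ls
D,\qquad D=\mu^{7/6}\nu^{3/2}\log(2\nu)+\mu^{1+\eps}\nu^2 .
\end{equation}
Now decompose the third factor $w$, with parameter $1/\nu$. By \eqref{ell}, its
elliptic part contributes $O(\mu^{7/6}\nu)$ to $\|fgw\|^2$.

A piece of $w$ transverse to the boundary solves a smooth equation on each side
of $y=0$, as in case (ii). The kernel of its propagator between points
$X,X'\in\R^3$ is $O(\nu^2\langle\nu|X-X'|\rangle^{-1})$. Schur's test for the
measure $|fg|^2dX$ and \eqref{pot} give $\|fgw\|^2\ls D$.

For a nearly tangential piece, conjugating it if necessary, we can choose $t$
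admissible both for $w$ and for the pair $f,g$. The reductions in case (iii)
preserve the level sets of $t$. Apply \eqref{S1} to $w$ with $\kappa=1$. Since
$E_\tau E_1\ls\tau\nu^2\langle\nu t\rangle^{-1/2}$, each of the $1/\tau$ slabs
contributes $O(\tau D)$ to $\|fgB_\tau w\|^2$. There are $O(\log2\nu)$ levels
$\tau$, so $\|fgw\|^2\ls D\log^2(2\nu)$. This proves \eqref{trilin}.\qed

\end{document}
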